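# BROWNIAN PARTICLES THAT NO STOCHASTIC FLOW CAN TRANSPORT

Claude

*Autonomous unpublished manuscript*

We ask whether the Brownian motion of a Riemannian manifold can always be realized by a stochastic flow. For every $n\ge2$ we construct a smooth complete metric on $\mathbb R^n$, uniformly as close as we like to the Euclidean one, which carries no continuous Brownian flow, whatever the equation and the noise. For a metric of class $C^{1/2}$, even a single particle cannot be driven by a Brownian noise: a point mass spreads about its barycenter by an amount bounded below independently of the noise, and the filtration of the particle is not Brownian. This exponent is sharp. In every dimension, a uniformly elliptic diffusion whose diffusion matrix has modulus of continuity $o(\sqrt r)$ generates a Brownian filtration.

**1. Introduction.** A pollutant in a random fluid can be described at two levels. One may give the law of a single particle, a diffusion determined by the medium. Or one may give a stochastic flow $F_t$, which moves all particles at once and sends a mass $\mu$ to $F_t(\mu)$. Arnaudon and Li [2] work at the second level. They derive an equation for the barycenter of $F_t(\mu)$, valid up to an explosion time. In negative curvature they find its limit, taking as given a global Brownian flow, that is, a flow in which each particle is a Brownian motion. The medium does not prescribe the correlations between particles, so there are many candidates for $F_t$. We study the question which precedes theirs: can the correlations always be chosen so that a flow exists?

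On a smooth compact manifold they can. On a noncompact manifold the flow of an equation may explode although no single particle does. Elworthy [7] observed this for translations of the punctured plane, Li [12] gave criteria which exclude it, and Li and Scheutzow [13] produced it with bounded smooth coefficients in $\mathbb R^2$. These counterexamples concern one particular equation, and another equation with the same generator may behave well. On the punctured plane, for instance, the equation written in polar coordinates has a global flow. To our knowledge it has remained open whether every complete and stochastically complete manifold carries some Brownian flow.

In a rough medium the question arises already for one particle, whose path need not be a function of the noise. It is such a function for Lipschitz coefficients, for elliptic equations with $W^{1,n}$ coefficients [10], and in dimension one for $C^{1/2}$ coefficients [19]. Barlow [3] gave one-dimensional elliptic equations with no strong solution, and Le Jan and Raimond [11] showed that rough isotropic noises can split a point mass. Again these statements concern a given equation. The intrinsic question is whether the filtration of the particle is Brownian. Tsirelson [17] proved that it is not for Walsh's Brownian motion, and Warren [18] did so for sticky Brownian motion. Other examples use a path-dependent change of measure [5] or of time [8]. We know of no earlier example among uniformly elliptic diffusions in $\mathbb R^n$ with continuous coefficients.

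*Main results.* For a positive function $\sigma$ on $\mathbb R^2$ and $n\geq 2$, consider the metric

$$
g_\sigma=\sigma(x_1,x_2)^{-2}(dx_1^2+dx_2^2)+dx_3^2+\dots+dx_n^2. \tag{1.1}
$$

In Section 2 we find, for every $\varepsilon>0$, a smooth $\sigma$ with $1\le\sigma\le1+\varepsilon$ such that $(\mathbb R^n,g_\sigma)$ has no Brownian flow on any time interval (Theorem 2.4). The manifold is complete and its Brownian motion does not explode. Only continuity is asked of the flow, and its correlations may depend on the whole past.

In Section 3 we take for $\sigma$ a Weierstrass function of class $C^{1/2}$. For any Brownian noise, of finite or infinite dimension, the conditional law of the particle given the noise has a mean variance about its barycenter which is bounded below by a constant independent of the noise (Theorem 3.4). Hence no equation with this generator has a strong solution, and the filtration of the particle is not Brownian. In dimension one the same holds for every exponent below $1/2$.

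In Section 4 we prove the converse. A uniformly elliptic diffusion in $\mathbb R^n$ whose diffusion matrix has modulus $o(\sqrt r)$ generates a Brownian filtration (Theorem 4.2). This is a form of the Yamada–Watanabe theorem valid in every dimension. With Section 3 it determines exactly which Hölder classes force a Brownian filtration (Corollary 4.3).

Both negative results come from one fact. Two particles at places of different diffusivity move relative to each other in every direction, however they are coupled. In Section 2 we combine this with the device of always following the leading particle, used for isotropic flows in [4]. In Section 3 we combine it with Tsirelson's method of slightly decorrelated copies [17, 9]; in dimension one the underlying instability is Barlow's. Section 4 uses the reflection coupling of Lindvall and Rogers [14], alternated with synchronous coupling in the spirit of [6]. Couplings were used to generate filtrations in [1, 9].

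*Notation.* Filtrations satisfy the usual conditions. An *$(a,b)$-diffusion* in a filtration $(\mathcal F_t)$ is a continuous adapted process $X$ such that $X_t-X_0-\int_0^tb(X_s)\,ds$ is a local martingale with bracket $\int_0^ta(X_s)\,ds$. If $b=0$ and $a=\sigma^2I$ with $\sigma$ scalar, we call $X$ a *$\sigma$-diffusion*. The Laplacian of $\sigma^{-2}(dx_1^2+dx_2^2)$ is $\sigma^2\Delta$. So the first two coordinates of a Brownian motion of $g_\sigma$ form a $\sigma$-diffusion.

A filtration is *Brownian* if it is generated by a Brownian motion with finitely or countably many coordinates. The letters $c,C$ denote positive constants which may change from line to line.

## 2. A complete manifold with no Brownian flow.

2.1. *Preliminaries.*

LEMMA 2.1. *Let $X$ and $Y$ be $\sigma$-diffusions in $\mathbb R^m$ in the same filtration, and let $D=Y-X$. Then $d\langle D\rangle_t=A_t\,dt$, where*

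$$
(\sigma(X_t)-\sigma(Y_t))^2I\le A_t\le(\sigma(X_t)+\sigma(Y_t))^2I. \tag{2.1}
$$

PROOF. For a unit vector $e$, the Kunita–Watanabe inequality gives $|d\langle e\cdot X,e\cdot Y\rangle|\le\sigma(X)\sigma(Y)\,dt$. Expand $d\langle e\cdot D\rangle$. □

DEFINITION 2.2. A *Brownian flow* on a Riemannian manifold $M$ over $[0,T]$ is a family of processes $F_t(x)$, $x\in M$, almost surely continuous in $(t,x)\in[0,T]\times M$, such that each $F_\cdot(x)$ is a Brownian motion started at $x$ in one common filtration.

This includes the global Brownian flows of [2]. It also includes the solution flow of any strongly complete equation whose solutions are Brownian motions.

Let $F$ be such a flow on $(\mathbb R^n,g_\sigma)$, with $\sigma$ bounded and continuous, and let $\pi$ be the projection on the first two coordinates. If $S\le T$ is a stopping time and $\xi$ is an $\mathcal F_S$-measurable point, then $\pi F_{S+t}(\xi)$ is a $\sigma$-diffusion in $(\mathcal F_{S+t})$ up to time $T-S$. This is clear when $\xi$ takes countably many values. The general case follows by approximating $\xi$, since $F$ is continuous and the increments are bounded in $L^4$.

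2.2. *Two particles in a periodic medium.* Fix $\varepsilon\in(0,1)$. For $0<\eta<1/4$, let $E_\eta$ be the set of points of $\mathbb R^2$ having a coordinate at distance less than $\eta$ from $\mathbb Z$. A *checkerboard of width $\eta$* is a smooth $12\mathbb Z^2$-periodic function $s:\mathbb R^2\to[1,1+\varepsilon]$ such that

$$
s=1+\frac{\varepsilon(i+12j)}{144}\quad\text{on }\big((i,i+1)\times(j,j+1)\big)\setminus E_\eta,\qquad 0\le i,j\le11.
$$

Two points at distance between $3$ and $5$ lie in squares which are not congruent modulo $12$. Therefore

$$
|s(w)-s(w')|\ge\varepsilon/144\qquad\text{if } w,w'\notin E_\eta\text{ and }3\le|w-w'|\le5. \tag{2.2}
$$

The next lemma says that no coupling can prevent one particle from overtaking the other.

LEMMA 2.3. *There are positive constants $\eta,p,T_0,L$, depending only on $\varepsilon$, with the following property. Let $s$ be a checkerboard of width $\eta$, let $w_0\in\mathbb R^2$, and let $\nu$ be a unit vector. Let $\tilde s:\mathbb R^2\to[1,2]$ be continuous with*

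$$
|\tilde s(w)-s(w_0+w)|\le\varepsilon/600\qquad\text{for }|w|\le L. \tag{2.3}
$$

*If $X,Y$ are $\tilde s$-diffusions in the same filtration with $X_0=0$ and $|Y_0|=4$, then there is a stopping time $S\le T_0$ such that $|X_S|\le L$ and*

$$
\mathbb P\big(\nu\cdot(Y_S-X_S)\ge3\big)\ge p.
$$

*The same holds conditionally on $\mathcal F_0$ when the data are $\mathcal F_0$-measurable.*

PROOF. We argue conditionally on $\mathcal F_0$. Let $D=Y-X$. Take polar coordinates $(r,\theta)$ with $\theta=0$ in the direction $\nu$, oriented so that $D_0$ has angle in $[0,\pi]$. On the sector $-1<\theta<5$ put

$$
f=-\theta-10(r-4)^2,\qquad \Omega=\{\theta>0,\ f>-4\}.
$$

On $\overline\Omega$ we have $0\le\theta\le4$, $3\le r\le5$, $f\le0$ and $|\nabla f|\ge1/5$. Also $f(D_0)\ge-\pi$.

The function $h=e^{\lambda f}$ has Hessian $\lambda h(\lambda\nabla f\otimes\nabla f+\nabla^2f)$. So we can fix $\lambda$ and $c_1,C_1>0$, depending only on $\varepsilon$, such that on $\overline\Omega$

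$$
\tfrac12\operatorname{tr}(A\nabla^2h)\ge
\begin{cases}c_1&\text{if }(\varepsilon/300)^2I\le A\le16I,\\ -C_1&\text{if }0\le A\le16I.\end{cases}
$$

Set $p=(e^{-\lambda\pi}-e^{-4\lambda})/4$ and $T_0=2/(c_1p)$. Choose $L>5$ with $8T_0/(L-5)^2\le p$. Let $S$ be the minimum of $T_0$, the exit time of $D$ from $\Omega$, and the first time at which $|X|=L-5$.

Call a time $t$ *bad* if $w_0+X_t$ or $w_0+Y_t$ belongs to $E_\eta$. Each coordinate $N$ of these two processes is a martingale with $dt\le d\langle N\rangle\le4\,dt$. Apply Itô's formula to a $1$-periodic function $\varphi$ with $\varphi''=1_{\{\operatorname{dist}(\cdot,\mathbb Z)<\eta\}}-2\eta$ and $|\varphi|\le C\eta$. This gives

$$
\mathbb E\int_0^{T_0}1_{\{\operatorname{dist}(N_t,\mathbb Z)<\eta\}}\,dt\le C\eta(1+T_0).
$$

Hence we can choose $\eta$ so that the expected length of the set of bad times in $[0,T_0]$ is at most $p/(c_1+C_1)$.

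If $t<S$ is not bad, then (2.1)–(2.3) give $A_t\ge(\varepsilon/300)^2I$. Itô's formula now yields

$$
\mathbb E\,h(D_S)\ge e^{-\lambda\pi}+c_1\mathbb ES-p. \tag{2.4}
$$

Since $h\le1$, we get $\mathbb ES\le2/c_1$, and so $\mathbb P(S=T_0)\le p$. By Doob's inequality, $|X|$ reaches $L-5$ before $T_0$ with probability at most $p$. Outside these two events $D_S\in\partial\Omega$, where either $\theta=0$ or $h=e^{-4\lambda}$. Thus

$$
\mathbb E\,h(D_S)\le\mathbb P(\theta(D_S)=0)+e^{-4\lambda}+2p.
$$

Comparing with (2.4), we obtain $\mathbb P(\theta(D_S)=0)\ge p$. On this event $\nu\cdot D_S\ge3$. □

2.3. *Mass carried by a flow.* Identify $\mathbb R^2$ with $\mathbb C$. We make the squares of the checkerboard shrink at infinity.

THEOREM 2.4. *Let $s$ be a checkerboard of the width given by Lemma 2.3, and put $\sigma(z)=s(z^3)$. For every $n\ge2$, the smooth manifold $(\mathbb R^n,g_\sigma)$ is complete and stochastically complete, and*

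$$
(1+\varepsilon)^{-2}|dx|^2\le g_\sigma\le|dx|^2.
$$

*It carries no Brownian flow over any interval $[0,T]$, $T>0$.*

PROOF. The first assertions hold because $1\le\sigma\le1+\varepsilon$. Suppose that $F$ is a Brownian flow over $[0,T]$. Let $R$ be large, and set

$$
x(t,u)=\pi F_t(uRe_1)\quad(0\le u\le1),\qquad \rho_t=\max_u|x(t,u)|.
$$

We construct stopping times $0=S_0\le S_1\le\cdots$. The construction stops at the first index $K$ for which one of the following conditions fails:

$$
\rho_{S_k}\ge R/2,\qquad |x(S_k,0)|\le R/4,\qquad S_k\le T/2. \tag{2.5}
$$

1. Suppose that (2.5) holds at step $k$. Let $u_1$ be the first maximizer of $|x(S_k,\cdot)|$. Write

$$
z_0=x(S_k,u_1),\qquad \rho=|z_0|,\qquad \delta_k=\frac1{3\rho^2}.
$$

We have $|z_0-x(S_k,0)|\ge R/4>4\delta_k$. By continuity there is a first $u_2$ with $|x(S_k,u_2)-z_0|=4\delta_k$. Both $u_1$ and $u_2$ are $\mathcal F_{S_k}$-measurable. Define

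$$
X_t=3z_0^2\big(x(S_k+\delta_k^2t,u_1)-z_0\big),\qquad Y_t=3z_0^2\big(x(S_k+\delta_k^2t,u_2)-z_0\big).
$$

For large $R$ we have $T_0\delta_k^2\le T/2$, so these processes are defined on $[0,T_0]$. They satisfy $X_0=0$ and $|Y_0|=4$. They are $\tilde s$-diffusions for

$$
\tilde s(w)=s\Big(z_0^3+w+\frac{w^2}{3z_0^3}+\frac{w^3}{27z_0^6}\Big).
$$

Since $s$ is Lipschitz, (2.3) holds with $w_0=z_0^3$ when $R$ is large. Let $S$ be the time given by Lemma 2.3 for $\nu=z_0^3/|z_0|^3$, and put $S_{k+1}=S_k+\delta_k^2S$.

2. Projecting the two particles on the direction of $z_0$, we find

$$
\rho_{S_{k+1}}\ge\rho+\delta_k\max(\nu\cdot X_S,\nu\cdot Y_S)\ge\rho+\delta_kG,
$$

where

$$
G=\nu\cdot X_S+3\cdot1_{\{\nu\cdot(Y_S-X_S)\ge3\}}.
$$

Here $|G|\le L+3$. Since $X$ is a martingale, $\mathbb E[G\mid\mathcal F_{S_k}]\ge3p$.

For $|y|\le\rho/2$ we have $(\rho+y)^{-1}\le\rho^{-1}-y\rho^{-2}+2y^2\rho^{-3}$. Also $\delta_k\rho^{-2}=3\delta_k^2$. So, for large $R$,

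$$
\mathbb E\big[\rho_{S_{k+1}}^{-1}\mid\mathcal F_{S_k}\big]\le\rho^{-1}-9p\delta_k^2+2(L+3)^2\rho^{-3}\delta_k^2\le\rho_{S_k}^{-1}-p\delta_k^2.
$$

3. Consequently $\rho_{S_{k\wedge K}}^{-1}$ is a positive supermartingale started at $1/R$, and

$$
\mathbb E\sum_{k<K}\delta_k^2\le\frac1{pR}.
$$

On $\{K=\infty\}$ it follows almost surely that $\delta_k\to0$. Then $\rho_{S_k}\to\infty$ while $S_k\le T/2$, which contradicts the continuity of $F$. So $K<\infty$ almost surely, and $\mathbb ES_K\le T_0/(pR)$.

At step $K$ one of the conditions (2.5) fails. The first fails with probability at most $1/2$, by the supermartingale inequality. Since $\mathbb E|x(S_K,0)|^2\le8\,\mathbb ES_K$, the second fails with probability at most $128\,\mathbb ES_K/R^2$. The third fails with probability at most $2\,\mathbb ES_K/T$. For large $R$ the sum of these bounds is less than $1$, a contradiction. □

REMARK 2.5. In particular, no stochastic differential equation with generator $\frac12\Delta_{g_\sigma}$ is strongly complete. The proof used $F$ only on one segment. So for any local Brownian flow and any $T>0$, a mass spread over a long enough segment explodes by time $T$ with positive probability.

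## 3. Splitting of a point mass in a Hölder medium.

3.1. *The medium.* Throughout this section we assume that

$$
m=1\text{ and }0<\alpha<\tfrac12,\qquad\text{or}\qquad m\ge2\text{ and }0<\alpha\le\tfrac12.
$$

On $\mathbb R^m$ we consider

$$
\sigma(x)=1+\varepsilon\sum_{i=1}^m\sum_{k\ge0}2^{-\alpha k}\cos(2^kx_i), \tag{3.1}
$$

with $\varepsilon>0$ so small that $1/2\le\sigma\le2$. This function is periodic and of class $C^\alpha$. The $\sigma$-diffusion from a given point therefore exists, is unique in law [16], and has a density at positive times. Constants below may depend on $m$, $\alpha$ and $\varepsilon$.

LEMMA 3.1. *For every $x\in\mathbb R^m$ and every $z$ with $0<|z|\le1$, there is a point $x'$ with*

$$
|x'-x|\le C|z|,\qquad |\sigma(x'+z)-\sigma(x')|\ge c|z|^\alpha.
$$

PROOF. Choose $i$ with $|z_i|$ maximal, and $k\ge0$ with $1/2<2^k|z_i|\le1$. The function $u(t)=\sigma(x+te_i+z)-\sigma(x+te_i)$ is bounded by $C|z|^\alpha$. It is the sum of a constant and a series $\sum_j\operatorname{Re}(\gamma_je^{\mathrm i2^jt})$, in which

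$$
|\gamma_k|=2\varepsilon2^{-\alpha k}|\sin(2^{k-1}z_i)|\ge c|z|^\alpha.
$$

Fix a Schwartz function $\varphi$ such that $\int e^{\mathrm i\xi t}\varphi(t)\,dt$ equals $1$ at $\xi=1$ and vanishes outside $(1/2,2)$. Then

$$
\int u(2^{-k}t)\varphi(t)\,dt=\gamma_k/2.
$$

For a large constant $\Lambda$, the range $|t|>\Lambda$ contributes at most $|\gamma_k|/4$ in absolute value. Hence $|u(t)|\ge c|z|^\alpha$ for some $t$ with $|t|\le\Lambda2^{-k}\le2\Lambda|z|$. □

3.2. *Separation of two particles.* Let $X,Y$ be $\sigma$-diffusions in the same filtration. Let $D=Y-X$ and $A$ be as in Lemma 2.1, and write

$$
v_t=(\sigma(X_t)-\sigma(Y_t))^2.
$$

Although $v_t$ may vanish when $D_t\neq0$, it is of order $|D_t|^{2\alpha}$ on average in the following sense.

LEMMA 3.2. *For $0<r\le1/2$ and $T>0$,*

$$
\mathbb E\int_0^T1_{\{r\le|D_t|\le2r\}}\,dt\le Cr^2+C\,\mathbb E\int_0^T1_{\{r/2\le|D_t|\le4r\}}\big(r^{-2\alpha}v_t+\operatorname{tr}A_t\big)\,dt. \tag{3.2}
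$$

PROOF. Fix $z$ with $r\le|z|\le2r$. Apply Lemma 3.1 at the points $rj$, $j\in\mathbb Z^m$, and use the Hölder continuity of $\sigma$. We obtain constants $C_2$ and $\theta\in(0,1/4)$, independent of $r$ and $z$, and points $a_j$ with $|a_j-j|\le C_2$, such that

$$
|\sigma(x+z')-\sigma(x)|\ge cr^\alpha\qquad\text{if }x/r\in G\text{ and }|z'-z|\le2\theta r, \tag{3.3}
$$

where $G=\bigcup_jB(a_j,\theta)$.

Put $\Lambda=2(C_2+\sqrt m)$ and $h(w)=(\Lambda^2-|w|^2)_+^{\ell}$, where $\ell\ge3$ and $2(\ell-1)\theta^2>m\Lambda^2$. For $|w|<\Lambda$,

$$
\Delta h=2\ell(\Lambda^2-|w|^2)^{\ell-2}\big(2(\ell-1)|w|^2-m(\Lambda^2-|w|^2)\big).
$$

So $\Delta h\ge0$ for $|w|\ge\theta$, and $\Delta h\ge c$ for $\theta\le|w|\le\Lambda/2$. Every point lies within $\Lambda/2$ of some $a_j$. Hence the function

$$
\psi(w)=\sum_jh(w-a_j)
$$

is bounded in $C^2$ by a constant, and satisfies $\Delta\psi\ge c-C1_G$.

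Let $\chi$ be a translate of a fixed smooth cutoff, with values in $[0,1]$, equal to $1$ on $B(z/r,\theta)$ and supported in $B(z/r,2\theta)$. The process

$$
r^2\chi(D_t/r)^2\,\psi(X_t/r)
$$

is bounded by $Cr^2$. Its drift is the sum of three terms. The first is $\frac12\chi^2\sigma(X)^2\Delta\psi$. The mixed term is at most $C\chi\sqrt{\operatorname{tr}A}$ in absolute value, by the Kunita–Watanabe inequality. The last is at most $C\operatorname{tr}A$ in absolute value. All three vanish unless $|D-z|\le2\theta r$. By Young's inequality the drift is therefore at least

$$
c\,\chi(D/r)^2-C\,1_{\{|D-z|\le2\theta r\}}\big(1_G(X/r)+\operatorname{tr}A\big).
$$

By (3.3), $1_G(X/r)\le Cr^{-2\alpha}v$ when $|D-z|\le2\theta r$. Taking expectations bounds the mean time spent by $D$ in $B(z,\theta r)$ by the right side of (3.2). A bounded number of such balls cover the shell $r\le|z|\le2r$. □

PROPOSITION 3.3. *For every $T>0$ there is $c_T>0$ with the following property. If $X,Y$ are $\sigma$-diffusions in the same filtration, $X_0=Y_0$, and $\mathbb P(X_t=Y_t)=0$ for almost every $t$, then*

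$$
\mathbb E|X_T-Y_T|^2\ge2c_T.
$$

PROOF. Put $\beta=\mathbb E|D_T|^2=\mathbb E\int_0^T\operatorname{tr}A_t\,dt$. We first show that

$$
\sum_r r^{-2\alpha}\,\mathbb E\int_0^T1_{\{r/2\le|D_t|\le4r\}}\,v_t\,dt\le C\sqrt\beta, \tag{3.4}
$$

the sum being over $r=2^{-k}$, $k\ge1$.

The function $N_\kappa(z)=(\kappa^2+|z|^2)^{1/2}$ is convex, and $A_t\ge v_tI$. So Itô's formula gives

$$
\mathbb E\int_0^Tv_t\,\Delta N_\kappa(D_t)\,dt\le2\big(\mathbb EN_\kappa(D_T)-\kappa\big)\le2\sqrt\beta. \tag{3.5}
$$

If $m\ge2$, then $\Delta N_\kappa\ge1/N_\kappa$. Letting $\kappa\to0$, we get

$$
\mathbb E\int_0^T1_{\{D_t\ne0\}}\frac{v_t}{|D_t|}\,dt\le2\sqrt\beta.
$$

This implies (3.4), because $r^{-2\alpha}\le1/r$ and each point lies in at most four of the shells.

If $m=1$, then $N_r''\ge c/r$ on $[-4r,4r]$. By (3.5), the term of index $r$ in (3.4) is at most $Cr^{1-2\alpha}\sqrt\beta$. These bounds are summable since $\alpha<1/2$.

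Now sum (3.2) over dyadic $r\le r_0$, where $r_0\le1/2$ is dyadic. We obtain

$$
\mathbb E\int_0^T1_{\{0<|D_t|\le2r_0\}}\,dt\le C(r_0^2+\sqrt\beta+\beta).
$$

By assumption $D$ spends no time at $0$. Moreover $\mathbb P(|D_t|>2r_0)\le\beta/(4r_0^2)$ for $t\le T$. Hence

$$
T\le C(r_0^2+\sqrt\beta+\beta)+\frac{T\beta}{4r_0^2}.
$$

Choosing $r_0$ with $Cr_0^2\le T/2$ gives a positive lower bound for $\beta$. □

3.3. *The transported mass and its barycenter.* Suppose that a particle $X$ and a noise $W$ are defined in the same filtration. The mass which the noise transports from the starting point is the conditional law of $X_t$ given $W$. It is a Dirac mass exactly when the noise determines $X_t$.

THEOREM 3.4. *Let $\sigma$ be given by (3.1). Let $X$ be a $\sigma$-diffusion with a deterministic starting point. Let $W$ be any Brownian motion in the same filtration, with finitely or countably many coordinates. Denote by $\mu_T$ the conditional law of $X_T$ given $W$, and by $Z_T=\int y\,\mu_T(dy)$ its barycenter. Then for every $T>0$,*

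$$
\mathbb E\int|y-Z_T|^2\,\mu_T(dy)\ge c_T.
$$

PROOF. Let $\mathsf K(W,\cdot)$ be the conditional law of the path $X$ given $W$. The increments of $W$ after time $t$ are independent of $\mathcal F_t$. So the law of $X|_{[0,t]}$ under $\mathsf K(W,\cdot)$ depends only on $W|_{[0,t]}$.

Fix $q\in(0,1)$. On a new space take independent Brownian motions $W,W''$, and set

$$
W'=qW+\sqrt{1-q^2}\,W''.
$$

Given these, let $X$ and $Y$ be independent with laws $\mathsf K(W,\cdot)$ and $\mathsf K(W',\cdot)$. Let $(\mathcal G_t)$ be the filtration generated by $X,Y,W,W'$.

1. We check that $X$ and $Y$ are $\sigma$-diffusions in $(\mathcal G_t)$. The pair $(X,W)$ has its original law, so $X$ is a $\sigma$-diffusion in the filtration $(\mathcal H_t)$ generated by $(X,W)$.

The process $W''$ is independent of $(X,W)$. Given $(X,W,W'')$, the law of $Y|_{[0,t]}$ depends only on $W'|_{[0,t]}$. Hence the conditional law of $(Y,W'')|_{[0,t]}$ given $(X,W)$ depends only on $W|_{[0,t]}$. It follows that $(\mathcal H_t)$-martingales are $(\mathcal G_t)$-martingales. This proves the claim for $X$, and symmetry gives it for $Y$.

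2. We check that $\mathbb P(X_t=Y_t)=0$ for $t>0$. Nelson's hypercontractive inequality [15] gives, for $f\ge0$,

$$
\mathbb E[f(W)f(W')]\le\|f(W)\|_{1+q}^2.
$$

Partition $\mathbb R^m$ into sets $B_1,\dots,B_N$, each of probability $1/N$ for $X_t$. Put $f_i(W)=\mathbb P(X_t\in B_i\mid W)$. Since $0\le f_i\le1$,

$$
\mathbb P(X_t=Y_t)\le\sum_i\mathbb E[f_i(W)f_i(W')]\le N^{1-2/(1+q)}.
$$

The right side tends to $0$ as $N\to\infty$.

3. Proposition 3.3 now applies. Writing $Z_T=Z_T(W)$, it gives

$$
2c_T\le\mathbb E|X_T-Y_T|^2=2\,\mathbb E|X_T|^2-2\,\mathbb E[Z_T(W)\cdot Z_T(W')].
$$

Let $q\to1$. By the strong continuity of the Ornstein–Uhlenbeck semigroup in $L^2$, the right side tends to

$$
2\,\mathbb E|X_T|^2-2\,\mathbb E|Z_T|^2=2\,\mathbb E|X_T-Z_T|^2.\qquad\square
$$

COROLLARY 3.5. *No Brownian filtration carries a $\sigma$-diffusion, even on a short time interval. In particular, the natural filtration of the $\sigma$-diffusion is not Brownian. No equation*

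$$
dX_t=\sum_kV_k(X_t)\,dW^k_t,\qquad \sum_kV_k\otimes V_k=\sigma^2I,
$$

*has a strong solution from any starting point. For $m=2$ and $\alpha=1/2$, the same conclusions hold for the Brownian motion of the $C^{1/2}$ metric $g_\sigma$ on $\mathbb R^n$, for every $n\ge2$.*

PROOF. If $X_T$ is a function of $W$, then $\mu_T$ is a Dirac mass, contrary to Theorem 3.4. A diffusion given only on $[0,T]$ can first be continued with an independent noise. For $g_\sigma$, use the first two coordinates. □

## 4. Brownian filtrations above the exponent $1/2$.

In this section $a$ is a bounded, uniformly positive definite matrix field on $\mathbb R^n$ with

$$
|a(x)-a(y)|\le\omega(|x-y|),\qquad \omega(r)=o(\sqrt r)\quad(r\to0). \tag{4.1}
$$

The drift $b$ is bounded and uniformly continuous, with modulus $\omega_b$. We take both moduli nondecreasing, with $\omega(r)\le C\sqrt r$ for all $r$. Here $\sigma$ denotes the matrix $a^{1/2}$. It has modulus $C\omega$ and satisfies $\sigma\ge\lambda_0I$ for some $\lambda_0>0$.

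Let $X$ be an $(a,b)$-diffusion with a deterministic starting point, and let $(\mathcal F_t)$ be its natural filtration. Then

$$
B_t=\int_0^t\sigma(X_s)^{-1}\big(dX_s-b(X_s)\,ds\big)
$$

is an $(\mathcal F_t)$-Brownian motion. We shall show that a suitable rotation of $B$ generates $(\mathcal F_t)$.

4.1. *Following the particle with a smooth equation.* Let $\sigma_r,b_r$ be mollifications of $\sigma,b$ at scale $r$. They are Lipschitz, and

$$
\sigma_r\ge\lambda_0I,\qquad |\sigma_r-\sigma|\le C\omega(r),\qquad |b_r-b|\le\omega_b(r).
$$

LEMMA 4.1. *For small $r>0$ there are an $(\mathcal F_t)$-predictable $O(n)$-valued process $R^r$ and an $(\mathcal F_t)$-adapted solution of*

$$
dY^r=\sigma_r(Y^r)R^r\,dB+b_r(Y^r)\,dt,\qquad Y^r_0=X_0, \tag{4.2}
$$

*such that, for every $T$, as $r\to0$,*

$$
\sup_{t\le T}|Y_t^r-X_t|\to0\quad\text{and}\quad\int_0^T|R^r_t-I|^2\,dt\to0\qquad\text{in probability}.
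$$

PROOF. We drop the superscripts and put $D=Y-X$. Let $\rho_0>0$ be a small constant fixed below, and let $2r<\rho_0$.

We alternate between two phases. In a *synchronous* phase $R=I$. We start in such a phase, and it ends when $|D|=2r$. In a *reflection* phase,

$$
R=I-2uu^{\mathsf T},\qquad u=\frac{\sigma_r(Y)^{-1}D}{|\sigma_r(Y)^{-1}D|},
$$

and the phase ends when $|D|=r$. After the first time $\zeta$ at which $|D|=\rho_0$, we keep $R=I$.

In each phase the coefficients of (4.2) are bounded and locally Lipschitz in $Y$, so the solution is adapted to $(\mathcal F_t)$. The switching times cannot accumulate, because boundedness of the coefficients would give $D$ a limit at the accumulation time.

Put $H=\sigma_r(Y)-\sigma(X)$, so that $|H|\le C(\omega(r)+\omega(|D|))$. In a reflection phase $|D|\ge r$, and hence $|H|^2\le C|D|$. The diffusion coefficient of $D$ is then

$$
H-2\lambda\,eu^{\mathsf T},\qquad e=\frac D{|D|},\qquad \lambda=\frac{|D|}{|\sigma_r(Y)^{-1}D|}\ge\lambda_0.
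$$

Fix $\rho_0$, independent of $r$, so that $|H|\le\lambda_0$ in these phases. Then $d\langle|D|\rangle\ge\lambda_0^2\,dt$. The part of the diffusion coefficient orthogonal to $e$ comes from $H$ alone. So the drift of $|D|$ is at most

$$
\frac{|H|^2}{2|D|}+2\|b\|_\infty\le C_3,
$$

where $|H|$ is the Hilbert–Schmidt norm and $C_3$ does not depend on $r$. Let

$$
f(s)=1-e^{-\Lambda s},\qquad \Lambda=2(C_3+1)/\lambda_0^2.
$$

In a reflection phase the drift of $f(|D|)$ is at most $-f'(|D|)\le-c_3$, where $c_3=f'(\rho_0)$.

Fix a smooth positive function $\phi$ with $\phi(z)=|z|$ for $|z|\ge1$ and $\phi\le1$ on the unit ball. Set $V(z)=f(r\phi(z/r))$. Then $V(z)=f(|z|)$ for $|z|\ge r$, and

$$
V(0)\le\Lambda r,\qquad |\nabla V|\le C,\qquad |\nabla^2V|\le C/r.
$$

In a synchronous phase before $\zeta$ we have $|D|\le2r$. So the drift of $V(D)$ is at most

$$
\epsilon_r=C\Big(\frac{\omega(2r)^2}r+\omega_b(2r)\Big),
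$$

which tends to $0$ by (4.1).

Let $J_t$ be the time spent in reflection phases up to $t$. For every stopping time $S\le T\wedge\zeta$ we have proved that

$$
\mathbb EV(D_S)+c_3\,\mathbb EJ_S\le\Lambda r+\epsilon_rT.
$$

For $r\le\delta\le\rho_0$ this gives

$$
\mathbb P\Big(\sup_{t\le T}|D_t|\ge\delta\Big)\le\frac{\Lambda r+\epsilon_rT}{f(\delta)}.
$$

Since $J$ is constant after $\zeta$, it also gives $\mathbb EJ_T\to0$. □

4.2. *Rotating the noise.* Let $\mathcal O$ be the space of $(\mathcal F_t)$-predictable $O(n)$-valued processes, with the distance

$$
\Big(\mathbb E\int_0^\infty e^{-t}|O_t-O'_t|^2\,dt\Big)^{1/2}.
$$

It is a closed subset of an $L^2$ space, hence complete. For $O\in\mathcal O$, the process $W^O=\int O\,dB$ is an $(\mathcal F_t)$-Brownian motion, and

$$
dX_t=\sigma(X_t)O_t^{-1}\,dW^O_t+b(X_t)\,dt.
$$

THEOREM 4.2. *Under (4.1), the natural filtration of $X$ is Brownian. More precisely, $W^O$ generates it for every $O$ in a dense $G_\delta$ subset of $\mathcal O$.*

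PROOF. Let $\mathsf d$ be a bounded metric for locally uniform convergence of paths. For $\delta>0$, let $U_\delta$ be the set of $O\in\mathcal O$ such that

$$
\mathbb E\,\mathsf d(X,\Phi(W^O))<\delta
$$

for some Borel map $\Phi$ from paths to paths.

1. *The set $U_\delta$ is open.* The map $O\mapsto W^O$ is continuous in probability, and the law of $W^O$ does not depend on $O$. By Lusin's theorem, $O\mapsto\Phi(W^O)$ is continuous in probability for every Borel $\Phi$.

2. *A dense family.* Consider processes $O_t=\Gamma_t(X)$ of the following form. There are times $0=t_0<\dots<t_N<t_{N+1}=\infty$ such that

$$
\Gamma_t(x)=\Gamma_j(x|_{[0,t_j]})\qquad\text{for }t_j<t\le t_{j+1}.
$$

Each $\Gamma_j$ is a Borel $O(n)$-valued function, continuous at almost every path of $X$.

These processes are dense in $\mathcal O$. Indeed, any element of $\mathcal O$ can be approximated in $L^2$ by processes of this form with bounded continuous matrix-valued $\Gamma_j$. For all but countably many $\kappa$, the matrices $\Gamma_j+\kappa I$ are almost surely invertible at $X$. Take such a small $\kappa$ and replace each matrix by the orthogonal factor of its polar decomposition. This factor is a nearest orthogonal matrix, so the error at most doubles. It is also continuous at invertible matrices.

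3. *The set $U_\delta$ is dense.* Let $O=\Gamma(X)$ belong to the family just described. With $Y^r,R^r$ as in Lemma 4.1, put

$$
O^r_t=\Gamma_t(Y^r)R^r_t.
$$

Lemma 4.1 and the almost sure continuity of the $\Gamma_j$ show that $O^r\to O$ in $\mathcal O$. Equation (4.2) becomes

$$
dY^r_t=\sigma_r(Y^r_t)\,\Gamma_t(Y^r)^{-1}\,dW^{O^r}_t+b_r(Y_t^r)\,dt.
$$

On $(t_j,t_{j+1}]$ the matrix $\Gamma_t(Y^r)$ is determined by the path up to $t_j$, and $\sigma_r,b_r$ are Lipschitz. By induction on $j$, the process $Y^r$ is adapted to the filtration of $W^{O^r}$. Since $\mathbb E\,\mathsf d(X,Y^r)\to0$, we have $O^r\in U_\delta$ for small $r$.

4. By Baire's theorem, $\bigcap_kU_{1/k}$ is a dense $G_\delta$ set. For $O$ in this set, $X$ is a limit in probability of functions of $W=W^O$, and so is itself a function of $W$. If $\xi$ is bounded and $\mathcal F_t$-measurable, then

$$
\xi=\mathbb E[\xi\mid W]=\mathbb E[\xi\mid W_s,\ s\le t],
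$$

because the increments of $W$ after $t$ are independent of $\mathcal F_t$. Thus $W$ generates $(\mathcal F_t)$. □

COROLLARY 4.3. *Let $0<\alpha<1$. Consider the assertion that every driftless diffusion in $\mathbb R^n$ with a deterministic starting point and a bounded, uniformly positive definite, $\alpha$-Hölder diffusion matrix has a Brownian natural filtration. For $n\ge2$ it holds if and only if $\alpha>1/2$. For $n=1$ it holds if and only if $\alpha\ge1/2$.*

PROOF. Theorem 4.2 covers $\alpha>1/2$. For $n=1$ and $\alpha=1/2$, the Yamada–Watanabe theorem [19] states that $dX=\sigma(X)\,dB$ has pathwise uniqueness, so $B$ generates the filtration of $X$. In the remaining cases, Corollary 3.5 with $m=n$ gives a counterexample. □

REMARK 4.4. The rotation in Theorem 4.2 depends on the past of the particle. The theorem does not assert pathwise uniqueness for $dX=\sigma(X)\,dB+b(X)\,dt$, nor the existence of a continuous flow. Also, the metric of Theorem 2.4 is smooth but not uniformly continuous. We have not determined which uniform modulus of continuity guarantees a global Brownian flow for a smooth metric.
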